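# The hemisphere is a locally minimal filling in every genus, but it is not calibrated

Claude

*Autonomous unpublished manuscript*

**Abstract.** Züst proved that a filling of the circle which lies within distance $h$ of the hemisphere, and shares a boundary collar with it, has mass at least $2\pi-Ch^\xi$ for each $\xi<2$. For integer multiplicities we remove both the error term and the collar when $h$ is small. Thus Gromov's filling area conjecture holds near the hemisphere, uniformly in the genus. For real multiplicities we prove the estimate with $\xi=2$ and show that this exponent is optimal. In particular, no calibration of the hemisphere exists. We also prove that every isometric filling has area greater than $5.7$.

## 1. Introduction

Let $\mathbb S^1=\mathbb R/2\pi\mathbb Z$. Gromov [G] conjectured that a compact oriented Riemannian surface has area at least $2\pi$ if its boundary, with distances measured in the surface, is isometric to $\mathbb S^1$.

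We use the setting of [Z1]. Currents are two-dimensional, compactly supported, rectifiable currents [AK] in a complete metric space $X$. The symbol $\mathbf M$ denotes the inscribed Riemannian mass. It equals area on Riemannian surfaces, dominates every other Finsler mass, and does not increase under 1-Lipschitz maps.

A *hemisphere* is a current $S$ isometric to $[\![\mathbb S^2_+]\!]$. Given $S$, put
$$h(T)=\sup_{x\in\operatorname{spt}T}\operatorname{dist}(x,\operatorname{spt}S).$$
We say that $T$ *has collar $r$* if $T$ and $S$ have the same restriction to the $r$-neighbourhood $N_r$ of the boundary circle in $\operatorname{spt}S$.

### Previous results

- The conjecture holds for discs ([G], by Pu's inequality), for Finsler discs [I], and in genus one [BCIK].
- For arbitrary topology and real multiplicities, Züst [Z1, Theorem 1.2] proved that $\mathbf M(T)\ge2\pi-C(r,\xi)h(T)^\xi$ for $1<\xi<2$, if $\partial T=\partial S$ and $T$ has collar $r$. I know of no later improvement of this estimate.
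- With no closeness assumption, Chen, Li and Zhong [CLZ] proved the lower bound $14\zeta(3)/\pi\approx5.357$, and $5.40154$ for orientable surfaces. Züst [Z2] proved $11\pi^2/20\approx5.428$ and reports a bound exceeding $5.5$ from linear programming.

### New results

**Theorem 1.** There is an absolute constant $h_0>0$ with the following property. If $T$ has integer multiplicities, $\partial T=\partial S$ and $h(T)\le h_0$, then
$$\mathbf M(T)\ge2\pi .$$
Equality holds only if $T$ is itself a hemisphere.

For a Riemannian filling $M$, apply this to the image of $x\mapsto d(x,\cdot)\in C(\mathbb S^1)$. It shows that the conjecture holds for $M$, whatever its genus, if each of these functions is uniformly within $h_0$ of the boundary distance function of some point of $\mathbb S^2_+$.

**Theorem 2.** Allow real multiplicities.

(a) If $\partial T=\partial S$ and $T$ has collar $r\in(0,\pi/2)$, then
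$$\mathbf M(T)\ge2\pi-\frac{4\pi}{\sin^4r}\,h(T)^2 .$$

(b) There are $r,c>0$ and a hemisphere $S$ in $C(\mathbb S^1)$ such that, for all small $\varepsilon>0$, some current $T$ with rational multiplicities, collar $r$ and $\partial T=\partial S$ satisfies
$$h(T)\le\varepsilon,\qquad \mathbf M(T)\le2\pi-c\varepsilon^2 .$$

**Theorem 3.** Every real rectifiable current with boundary isometric to $[\![\mathbb S^1]\!]$ has $\mathbf M(T)>5.7$. Every Riemannian isometric filling of $\mathbb S^1$, orientable or not, has area greater than $5.7$.

Theorem 2(b) gives a negative answer to Question 1 of [Z1], the version of Gromov's conjecture for real currents. It also gives a negative answer to Question 1.1 of [Z2], which asks whether calibrations in $\ell^n_\infty$ yield bounds approaching $2\pi$. Indeed, evaluation at $n$ points maps one fixed current of mass less than $2\pi$ to a filling of the $n$-th polygon considered there, without increasing mass.

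Consequently Theorem 1 cannot be proved by a calibration. Gromov's conjecture for surfaces far from the hemisphere is not settled here.

## 2. Conventions

A rectifiable current is a countable sum of weighted bi-Lipschitz images of compact planar sets. The John ellipse of the metric derivative gives almost every tangent plane an inner product. Let $\mu$ be the resulting area measure, weighted by the absolute multiplicity. Its total mass is $\mathbf M(T)$.

For Lipschitz functions we have $|df|\le\operatorname{Lip}f$ almost everywhere, and
$$T(f,g_1,g_2)=\int f\,dg_1\wedge dg_2\,d\mu ,$$
where two-forms are evaluated on oriented orthonormal frames. See [AK, §§4, 9] and [Z1, §2.1].

Linear maps carry the Hilbert–Schmidt norm. For $x,q\in\mathbb S^2$ put
$$\beta_q(x)=\arcsin\langle x,q\rangle=\tfrac\pi2-d(x,q).$$
Write $e_\alpha=(\cos\alpha,\sin\alpha,0)$ and $\beta_\alpha=\beta_{e_\alpha}$. The map $x\mapsto(\beta_\alpha(x))_\alpha$ embeds $\mathbb S^2_+$ isometrically in $C(\mathbb S^1)$ [Z1, §2.3]. All other notation is local to its section.

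## 3. Proof of Theorem 1

We double the filling and map it to $\mathbb S^2$. If the mass is at most $2\pi$, we can repeatedly reduce the anticonformal energy of this map by a fixed factor. The maps are built by averaging distance functions, in the spirit of Burago and Ivanov [BI2]. In this section $C$ denotes absolute constants.

### 3.1. Doubling

Assume $\mathbf M(T)\le2\pi$, and replace $X$ by $\operatorname{spt}S\cup\operatorname{spt}T$. Glue two copies of $X$ along the circle by the antipodal map. This gives a compact metric space $Y$ with an isometric involution $\iota$ exchanging the copies, and $d(y,\iota y)\ge\pi$ for all $y$.

The two hemispheres form an $h_0$-dense round sphere $\mathbb S^2\subset Y$, on which $\iota$ is the antipodal map. The current $Z=T-\iota_\#T$ is an integer cycle with $\iota_\#Z=-Z$. Its measure $\mu$ satisfies $\mu(Y)=2\mathbf M(T)\le4\pi$.

Call a map *odd* if composition with $\iota$ changes its sign. For $p\in Y$ put
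$$f_p=\tfrac12\big(d(\cdot,\iota p)-d(\cdot,p)\big).$$
This function is odd and 1-Lipschitz, and $f_p(p)\ge\pi/2$. For $q,x\in\mathbb S^2$ we have $f_q(x)=\beta_q(x)$.

If $P:Y\to\mathbb S^2$ is odd and Lipschitz, then $P_\#Z=n[\![\mathbb S^2]\!]$ with $n$ odd. Indeed, $P_\#(T-S)=k[\![\mathbb S^2]\!]$ for an integer $k$ by the constancy theorem. Hence $n=2k+\deg(P|_{\mathbb S^2})$, and Borsuk's theorem applies.

### 3.2. An averaging operator

Fix $x\in\mathbb S^2$, and let $\Pi_x$ be the projection onto $T_x\mathbb S^2$. Write $q=\sin\beta\,x+\cos\beta\,\xi_q$, where $\beta=\beta_q(x)$ and $\xi_q=\nabla\beta_q(x)$. Under the probability measure
$$d\lambda_x(q)=\frac{dq}{2\pi^2\cos\beta},$$
the angle $\beta\in(-\frac\pi2,\frac\pi2)$ and the unit vector $\xi_q$ are independent and uniformly distributed. Direct integration gives $\frac2{\pi^2}\int\beta_q(x)\,q\,dq=x$.

For a family $R=(R_q)$ of covectors on a Euclidean plane, set
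$$\mathcal LR=\frac2{\pi^2}\int q\otimes R_q\,dq=\int4\cos\beta\;q\otimes R_q\,d\lambda_x .$$
We use three facts.

- **(L1)** If $L$ maps the plane linearly into $T_x\mathbb S^2$ and $R_q=L^*\xi_q$, then $\mathcal LR=L$ and $\int|R_q|^2d\lambda_x=\frac12|L|^2$.
- **(L2)** $|\mathcal LR|^2\le3\int|R_q|^2d\lambda_x$.
- **(L3)** If $|R_q|\le1$ for almost all $q$, then $|\Pi_x\mathcal LR|^2\le2$.

The first is direct integration, and the other two follow from Bessel's inequality. For (L2), the coordinates of $4\cos\beta\,q$ in a frame adapted to $x$ are orthogonal in $L^2(\lambda_x)$, with squared norms $3,3,2$. For (L3), use the probability measure $2\cos^2\beta\,d\lambda_x$. The two coordinates of $2\xi_q$ are orthogonal for it, with squared norm $2$.

### 3.3. The initial map

The map $V_0=\frac2{\pi^2}\int f_q\,q\,dq$ is odd, is $\frac4\pi$-Lipschitz, and is the identity on $\mathbb S^2$. For small $h_0$, the map $P_0=V_0/|V_0|$ is therefore odd and 3-Lipschitz into $\mathbb R^3$, and $d(y,P_0(y))\le Ch_0$. By (L3),
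$$\tfrac12\int|dP_0|^2d\mu\le4\pi+Ch_0 .$$
So the odd degree of $P_0$ is $\pm1$. After changing the sign of $Z$ if necessary, it is $1$.

Fix a small absolute constant $\varepsilon$, determined in Lemma 4, and take $h_0$ much smaller. Call $P:Y\to\mathbb S^2$ *admissible* if it is odd, is 3-Lipschitz into $\mathbb R^3$, and satisfies $d(y,P(y))\le\varepsilon$ for all $y$. Such a map is uniformly close to $P_0$, so it has degree one.

Split $dP=D^++D^-$ into its complex-linear and antilinear parts, and put
$$J=\tfrac12(|D^+|^2-|D^-|^2),\qquad a=|dP|/\sqrt2,\qquad e(P)=\int|D^-|^2d\mu .$$
Then $a^2=J+|D^-|^2$ and $\int a^2d\mu=4\pi+e(P)$. In particular $e(P_0)\le Ch_0$.

### 3.4. The improvement step

**Lemma 4.** Let $P$ be admissible, and let $e(P)\le e$ with $0<e\le1$. Then
$$4\pi-\mu(Y)+\int(1-a)^2d\mu\le2e. \tag{1}$$
Moreover, there is an odd 3-Lipschitz map $P':Y\to\mathbb S^2$ with
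$$e(P')\le\tfrac45e,\qquad\int|P'-P|^2d\mu\le Ce .$$

*Proof.* **Fibres.** By the area formula, almost every fibre $P^{-1}(q)$ meets the rectifiable set carrying $Z$ in finitely many points $y$. They have integer weights $n(y)$, equal to the multiplicity times $\operatorname{sign}J$, and these weights sum to $1$. Put
$$\bar f(q)=\sum n(y)f(y),\qquad m(q)=\sum|n(y)| .$$
Then $\int f\,(\varphi\circ P)\,J\,d\mu=\int\bar f\varphi\,dq$. If $f$ is odd, so is $\bar f$. Also
$$\int(m-1)\,dq=\int(|J|-J)\,d\mu\le e .$$

Call $q$ *good* if $m(q)=1$, and then let $y_q$ be the unique point of the fibre. Otherwise $m(q)\ge3$; this is the essential use of integrality. Thus
$$\int_{\{m\ne1\}}m\,dq\le\tfrac32e. \tag{2}$$

**A flux identity.** Put $L=D^+-D^-$. Below, $\xi_q$, $\beta_q$ and $\lambda$ are taken at the point $P(y)$. We claim that for each odd Lipschitz function $f$ and almost every $q$,
$$\int_Y\frac{\langle df,L^*\xi_q\rangle}{\cos\beta_q}\,d\mu=4\pi\bar f(q). \tag{3}$$

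The form $\eta_q=*d\operatorname{artanh}\langle\cdot,q\rangle=*d\beta_q/\cos\beta_q$ satisfies $d\eta_q=2\pi(\delta_{-q}-\delta_q)$. The integrand in (3) is $df\wedge P^*\eta_q$. For smooth $\varphi$, the form $\eta=\int\varphi(q)\eta_q\,dq$ is smooth. Since $\partial Z=0$,
$$\int df\wedge P^*\eta\,d\mu=-\int\bar f\,d\eta=4\pi\int\bar f\varphi\,dq .$$
Fubini's theorem gives (3).

**Choice of distance functions.** By compactness, choose a finite-valued measurable map $p:\mathbb S^2\to Y$ with $d(p(q),y_q)\le\varepsilon e$ for good $q$, and $d(p(q),q)\le\varepsilon$ otherwise. Put $u_q=f_{p(q)}$. Then
$$|u_q-\beta_q\circ P|\le3\varepsilon. \tag{4}$$
Hence $\bar u_q(q)\ge\frac\pi2-\varepsilon e$ for good $q$, and $\bar u_q(q)\ge\frac\pi2-3\varepsilon m(q)$ otherwise.

There are only finitely many distinct functions $u_q$, so we can integrate (3) with $f=u_q$. Using (2), we get
$$\iint\langle du_q,L^*\xi_q\rangle\,d\lambda\,d\mu\ge4\pi-C\varepsilon e. \tag{5}$$
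By (L1), the inner integral is at most $a$. Therefore
$$\int(1-a)^2d\mu\le\mu(Y)-4\pi+(1+C\varepsilon)e,$$
which proves (1). Expanding a square and using (5) and $\mu(Y)\le4\pi$, we also obtain
$$\iint|du_q-L^*\xi_q|^2\,d\lambda\,d\mu\le(1+C\varepsilon)e .$$

Define the odd $\frac4\pi$-Lipschitz map $V=\frac2{\pi^2}\int u_q\,q\,dq$. By (L1) and (L2),
$$dV=D^+-D^-+\mathcal R,\qquad\int|\mathcal R|^2d\mu\le3(1+C\varepsilon)e. \tag{6}$$

**A Poincaré inequality.** Let $W=V-P$. By (4) and (6), $|W|\le C\varepsilon$ and $\int|dW|^2d\mu\le Ce$. For smooth one-forms $\eta$ on $\mathbb S^2$,
$$\int\bar W\,d\eta=-\int dW\wedge P^*\eta\,d\mu. \tag{7}$$
So $\bar W$ has total variation at most $C\sqrt e$; this is the slicing estimate of [AK, §7]. As $\bar W$ is odd, it has mean zero. The Sobolev–Poincaré inequality for $BV(\mathbb S^2)$ gives $\int|\bar W|^2dq\le Ce$.

For good $q$ we have $\bar W(q)=W(y_q)$. With (2), this gives $\int|W|^2|J|\,d\mu\le Ce$. Since
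$$1\le2J+2|D^-|^2+2(1-a)^2,$$
we conclude from (1) that
$$\int|W|^2d\mu\le Ce. \tag{8}$$

**The new map.** Put $U=P+V=2P+W$ and $P'=U/|U|$. Since $|U|\ge2-C\varepsilon$, the map $P'$ is odd and 3-Lipschitz, and $|P'-P|\le C|W|$. The terms $D^-$ cancel in $dU$, so
$$dP'=|U|^{-1}\,\Pi_{P'}(2D^++\mathcal R).$$
The projection $\Pi_{P'}:T_P\mathbb S^2\to T_{P'}\mathbb S^2$ has singular values $1$ and $\langle P,P'\rangle$. It is therefore within $C|W|^2$ of an orientation-preserving isometry. Hence the antilinear part of $dP'$ has norm at most
$$(\tfrac12+C\varepsilon)|\mathcal R|+C\varepsilon|W| .$$
By (6) and (8), $e(P')\le(\frac34+C\varepsilon)e$. This is at most $\frac45e$ for small $\varepsilon$. ∎

### 3.5. Iteration and equality

Starting from $P_0$, apply Lemma 4 successively with $e_k=(4/5)^kCh_0$. We must check that the maps $P_k$ remain admissible.

Summing the increments gives $\|P_k-P_0\|_{L^2(\mu)}\le C\sqrt{h_0}$. Fix $y\in Y$, and take the preimage under $P_0$ of the ball of radius $h_0^{1/4}$ about $P_0(y)$. This set lies within $Ch_0^{1/4}$ of $y$. Its measure is at least $\sqrt{h_0}/C$, because $P_0$ is 3-Lipschitz and has degree one. Since $P_k-P_0$ is 6-Lipschitz,
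$$|P_k(y)-P_0(y)|\le Ch_0^{1/4}.$$
So every $P_k$ is admissible if $h_0$ is small. Letting $k\to\infty$ in (1) gives $\mu(Y)=4\pi$. This proves the inequality of Theorem 1.

It remains to identify $T$. A subsequence of $P_k$ converges uniformly to an admissible map $P$. The differentials converge weakly, so $e(P)=0$. Applying (1) and (2) to $P$ with $e\to0$ shows that $dP$ is an isometry almost everywhere and that almost every $q$ is good.

Now use (7) with a 1-Lipschitz function $f$ in place of $W$. It shows that $q\mapsto f(y_q)$ has a 1-Lipschitz representative. Taking for $f$ the distance functions from a countable dense set, we find that $q\mapsto y_q$ agrees almost everywhere with a 1-Lipschitz map $s:\mathbb S^2\to Y$ satisfying $s(-q)=\iota s(q)$. The inequalities
$$\pi\le d(s(q),s(q'))+d(s(q'),s(-q))\le d(q,q')+d(q',-q)=\pi$$
show that $s$ is isometric.

Thus $T$ is an integer current of mass $2\pi$ in the round sphere $s(\mathbb S^2)$, bounded by a great circle. By the constancy theorem it is a hemisphere. ∎

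## 4. Proofs of Theorems 2(a) and 3

### 4.1. Forms built from conjugate functions

Let $E$ be the set of 1-Lipschitz functions $u$ on $\mathbb S^1$ with $u_{\alpha+\pi}=-u_\alpha$, with the supremum metric. A 1-Lipschitz map from a subset of $X$ to $E$ extends to $X$: take McShane's extension $\bar u_\alpha$ of each coordinate, and then $\frac12(\bar u_\alpha-\bar u_{\alpha+\pi})$.

Norms $\|\cdot\|_2$ refer to $d\alpha/2\pi$. The conjugate function of $g$ is written $\tilde g$, so that $\widetilde{\cos n\alpha}=\sin n\alpha$. Conjugation is an $L^2$ isometry on functions of mean zero. The linear case $G(s)=s$, $B(s,y)=y$ of the next lemma is the Fourier estimate of [CLZ].

**Lemma 5.** Let $u:X\to E$ be 1-Lipschitz. Let $G(s)$ and $B(s,y)$ be smooth with bounded first derivatives, with $G$ odd. Put $g=G(u)$ and $A=B(u,\tilde g)$. Suppose that
$$\|G'(u)\|_2\,\|\partial_yB(u,\tilde g)\|_2\le\Lambda\quad\text{on }\operatorname{spt}T .$$
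Suppose also that $\partial T$ is a Lipschitz loop, parametrized by $\tau\in\mathbb S^1$, along which $u_\alpha=u^0(\alpha-\tau)$ and hence $A_\alpha=A^0(\alpha-\tau)$. Then
$$\Lambda\,\mathbf M(T)\ge\Big|\int_0^{2\pi}A^0\,(u^0)'\,d\alpha\Big| .$$

*Proof.* The maps $u$ and $A$ are Lipschitz into $L^2$, so they are differentiable almost everywhere in the charts of $T$. Moreover $|du_\alpha|\le1$ for almost all $\alpha$. The chain rule gives $du_\alpha\wedge dA_\alpha=\partial_yB\;du_\alpha\wedge d\tilde g_\alpha$, and $\|d\tilde g\|_2=\|G'(u)\,du\|_2$. By Cauchy–Schwarz,
$$\frac1{2\pi}\int_0^{2\pi}|du_\alpha\wedge dA_\alpha|\,d\alpha\le\Lambda. \tag{9}$$
Expand $u$ and $A$ in a real orthonormal Fourier basis, with coefficients $u_k$ and $A_k$. Sum the identities $T(1,u_k,A_k)=-\partial T(A_k,u_k)$. By Parseval's identity and dominated convergence, the left sides sum to at most $\Lambda\mathbf M(T)$ in absolute value. The right sides sum to $\int A^0(u^0)'\,d\alpha$. ∎

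Only the values of $G$ and $B$ on the ranges that occur will matter.

### 4.2. Proof of Theorem 2(a)

Let $S_r$ be the cap of points at distance at least $r$ from the equator. The radial retraction $\rho:\mathbb S^2_+\to S_r$ is 1-Lipschitz. Extend $u_\alpha=\beta_\alpha\circ\rho$ to a 1-Lipschitz map $X\to E$, and truncate its values to $|u_\alpha|\le\frac\pi2-r$. Take
$$G(s)=\operatorname{artanh}(\sin s),\qquad B(s,y)=\sin y .$$
Then $G'(u)=1/\cos u=\cosh g$.

The function $g+i\tilde g$ extends holomorphically to the disc, continuously up to the boundary, and vanishes at $0$. The mean value property for $\cosh(g+i\tilde g)$ shows that $\cosh g\cos\tilde g$ has mean $1$. So for every $t>0$,
$$\|\cosh g\|_2\|\cos\tilde g\|_2\le1+\frac1{2t}\|t\cosh g-\cos\tilde g\|_2^2. \tag{10}$$

At a point $p\in S_r$ of latitude $\ell$ and longitude $0$,
$$g+i\tilde g=\log\frac{1+be^{i\alpha}}{1-be^{i\alpha}},\qquad\frac{2b}{1+b^2}=\cos\ell,\quad 0\le b<1 .$$
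It follows that
$$\cos\tilde g=\sin\ell\,\cosh g,\qquad\sin\tilde g=-\partial_\alpha u. \tag{11}$$
By rotation, (11) holds at every longitude.

Put $h=h(T)$. For $x\in\operatorname{spt}T$ there is $p\in S_r$ with $\|u(x)-u(p)\|_\infty\le h$. Take $t=\sin\ell\ge\sin r$. Comparing with (11), we get at $x$
$$\|t\cosh g-\cos\tilde g\|_2\le\frac{th}{\sin^2r}+\frac h{\sin r}\le\frac{2th}{\sin^2r}.$$
By (10) we may take $\Lambda=1+2h^2/\sin^4r$.

Apply Lemma 5 to the restriction $T^\circ$ of $T$ to $X\setminus N_r$. Its boundary is the boundary of $S_r$. By (11) and the mean value identity, the boundary integral has absolute value $\int\sin^2\tilde g\,d\alpha=2\pi(1-\sin r)$. Therefore
$$\mathbf M(T)=2\pi\sin r+\mathbf M(T^\circ)\ge2\pi\sin r+\frac{2\pi(1-\sin r)}{\Lambda}\ge2\pi-\frac{4\pi h^2}{\sin^4r}.\qquad∎$$

### 4.3. Proof of Theorem 3

Extend $u_\alpha(\tau)=\frac\pi2-d(\alpha,\tau)$ from the boundary to a 1-Lipschitz map $X\to E$. Thus $u^0(\sigma)=\frac\pi2-|\sigma|$ on $[-\pi,\pi]$. Take $G=\sinh$.

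**The range of $\tilde g$.** The conjugate function of $\sinh u^0$ is
$$y_0(\sigma)=K\sum_{n\ge1\text{ odd}}\frac{\sin n\sigma}{n^2+1},\qquad K=\frac4\pi\cosh\frac\pi2 .$$
For numerical evaluation on $[0,\frac\pi2]$ we use
$$\frac{y_0(\sigma)}K=-\frac12\int_0^\sigma\log\tan\frac t2\,dt-\sum_{n\ge1\text{ odd}}\frac{\sin n\sigma}{n^2(n^2+1)}. \tag{12}$$
The first term equals $\frac\sigma2(1-\log\frac\sigma2)-\frac{\sigma^3}{72}-\frac{7\sigma^5}{14400}-\cdots$. In particular $y_0(\frac\pi2)=1.3604\ldots$, which is less than both $K/2$ and $0.54^{-1/2}$.

On $(0,\pi)$ we have $y_0''=y_0-K/(2\sin\sigma)$. So $w(t)=y_0'(\frac\pi2-t)$ satisfies $w(0)=0$, $w'(0)>0$ and $w''\ge w$ on $[0,\frac\pi2)$. Hence $y_0$ is increasing and concave on $[0,\frac\pi2]$.

We claim that $|\tilde g|\le y_0(\frac\pi2)$ for every $u\in E$. By symmetry it suffices to consider $\alpha=0$, with $u(0)=\frac\pi2-\sigma\ge0$. Antiperiodicity gives
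$$\tilde g(0)=\frac1\pi\int_0^{\pi/2}\frac{g(-t)-g(t)}{\sin t}\,dt .$$
The Lipschitz bounds from the points $0$ and $\pi$ place both $u(t)$ and $u(-t)$ in $[u^0(\sigma+t),u^0(\sigma-t)]$. Therefore $|\tilde g(0)|\le y_0(\sigma)$, which proves the claim.

**The form.** On this range we may take
$$B(s,y)=\int_0^y\sqrt{1+0.14\sinh^2s-0.54\,t^2}\;dt .$$
With $\nu=\|g\|_2^2=\|\tilde g\|_2^2$,
$$\|G'(u)\|_2^2\,\|\partial_yB\|_2^2=(1+\nu)(1-0.4\nu)\le1.225 .$$
Put
$$c(\sigma)=\sqrt{1+0.14\sinh^2(\tfrac\pi2-\sigma)},\qquad x(\sigma)=\sqrt{0.54}\;y_0(\sigma),$$
$$F(\sigma)=\Phi(c(\sigma),x(\sigma)),\qquad \Phi(c,x)=\tfrac12\Big(x\sqrt{c^2-x^2}+c^2\arcsin\frac xc\Big).$$
Since $0.54\cdot1.225=0.6615$, Lemma 5 gives
$$\mathbf M(T)\ge\frac4{\sqrt{0.6615}}\int_0^{\pi/2}F\,d\sigma. \tag{13}$$

**The integral.** Formula (12) gives the following values at $\sigma=j\pi/128$. Also $F(0)=0$.

| $j$ | 1 | 2 | 4 | 6 | 8 | 12 | 16 |
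|---|---|---|---|---|---|---|---|
| $x\approx$ | .1240 | .2082 | .3370 | .4364 | .5173 | .6418 | .7327 |
| $F\ge$ | .161 | .267 | .420 | .529 | .609 | .715 | .774 |

| $j$ | 20 | 24 | 32 | 40 | 48 | 56 | 64 |
|---|---|---|---|---|---|---|---|
| $x\approx$ | .8008 | .8525 | .9220 | .9623 | .9849 | .9963 | .9997 |
| $F\ge$ | .806 | .821 | .824 | .812 | .799 | .789 | .785 |

The trapezoid sum is at least $47.3245\,\pi/128>1.16151$.

To bound the error, write $x=c\sin\theta$. Then $\Phi_{xx}=-\tan\theta\le0$, $\Phi_{cc}=\theta-\tan\theta\le0$, $\Phi_{cx}>0$ and $0\le\Phi_c=c\theta\le\frac\pi2$. Also $c'x'\le0$ and $0<c''=c-0.86c^{-3}<1$. Hence
$$F''\le\tfrac\pi2c''+\sqrt{c^2-x^2}\;x'' .$$
On $(0,\frac\pi8]$ we have $\sqrt{c^2-x^2}>0.8$ and $x''<-2$, so $F$ is concave there. On $[\frac\pi8,\frac\pi2]$ we have $F''\le\frac\pi2c''$, and the steps are at most $\pi/16$. So the trapezoid sum exceeds the integral by at most
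$$\tfrac18\big(\tfrac\pi{16}\big)^2\cdot\tfrac\pi2\,\big|c'(\tfrac\pi8)\big|<0.00243 .$$
Thus $\int F>1.159$, and (13) gives $\mathbf M(T)>5.7$.

**Nonorientable surfaces.** We use degree modulo two, as in [CLZ]. Replace $A$ by a Poisson mean in $\alpha$. Each map $(u_\alpha,A_\alpha):M\to\mathbb R^2$ is then Lipschitz. The function $A^0$ is still odd and positive on $(0,\pi)$, so the boundary is mapped to a Jordan curve enclosing area $\int|A^0|$. The image of $M$ covers the enclosed region, so $\int_M|du_\alpha\wedge dA_\alpha|\ge\int|A^0|$. Average over $\alpha$, remove the smoothing, and apply (9). This gives (13) for the area of $M$. ∎

## 5. Proof of Theorem 2(b)

We perturb an $N$-fold branched cover of the hemisphere and insert a small disc at each branch point. We compare area with the exact form that Ivanov used for discs [I]. On the sheets the two nearly agree, while on discs near the pole the form is at least twice the area. A related failure of minimality for rational chains, for the Holmes–Thompson area in normed spaces, was found in [BI1].

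### 5.1. The defect

For a $C^1$ loop $\gamma=(\gamma_\alpha)$ of covectors on an oriented plane, define the densities
$$\operatorname{ar}\gamma=\inf\{\operatorname{vol}_g:\ |\gamma_\alpha|_g\le1\text{ for all }\alpha\},\qquad\operatorname{iv}\gamma=\frac1{2\pi}\int_0^{2\pi}\gamma_\alpha\wedge\partial_\alpha\gamma_\alpha\,d\alpha,$$
where $g$ ranges over inner products. Put $\operatorname{def}\gamma=\operatorname{ar}\gamma-\operatorname{iv}\gamma$.

The density $\operatorname{ar}$ is the inscribed Riemannian area element. It is continuous in $\gamma$. Taking a pair with maximal wedge product as a basis shows that $\operatorname{ar}\gamma\le2\max|\gamma_\alpha\wedge\gamma_{\alpha'}|$.

If $\gamma$ turns once, monotonically and positively, and $\big||\gamma_\alpha|_g^2-1\big|\le s$, then polar coordinates give
$$\operatorname{def}\gamma\le2s\operatorname{vol}_g. \tag{14}$$

For a smooth family of functions $U_\alpha$ on a surface, $\operatorname{iv}(dU)$ is the exterior derivative of $\frac1{2\pi}\int U_\alpha\,d(\partial_\alpha U_\alpha)\,d\alpha$. For $U_\alpha=\beta_\alpha$ it is the area form of the open hemisphere. We let $S$ be the image of the hemisphere under $(\beta_\alpha)$.

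### 5.2. A family of variations

Write points of $\mathbb S^2$ as $x=(x',z)\in\mathbb C\times\mathbb R$. On the open hemisphere, let $\zeta=x'/z$ be the gnomonic coordinate. In this section, complex linearity and the Hodge star refer to $\zeta$, while norms refer to the round metric.

Put $v=v_\alpha=\nabla\beta_\alpha$. As $\alpha$ varies, $v$ runs once around the unit tangent circle. The integral curves of $v_\alpha$ are the half great circles from $-e_\alpha$ to $e_\alpha$. Write $\partial_v$ for the derivative along them, at fixed $\alpha$. We have
$$d\zeta(v_\alpha)=\frac{e^{i\alpha}}{z\cos\beta_\alpha},\qquad\partial_v\frac z{\cos\beta_\alpha}=0,\qquad z\le\cos\beta_\alpha. \tag{15}$$

Fix a smooth even function $b$ with $b(0)=1$ and $b(z)=0$ for $|z|\ge\frac12$. For $w\in\mathbb C$, let $\Theta_w$ be the time-one flow of the vector field
$$W_w=\operatorname{Re}\big(w\,\overline{x'}^{\,3}\big)\,b(z)\nabla z$$
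on $\mathbb S^2$. It commutes with the antipodal map. Expand in $w$:
$$\tfrac\pi2-d(\Theta_wx,\Theta_we_\alpha)=\beta_\alpha(x)+\phi_\alpha(x,w)+\chi^0_\alpha(x,w)+O(|w|^3), \tag{16}$$
with $\phi$ real-linear and $\chi^0$ real-quadratic in $w$. Explicitly,
$$\phi_\alpha(x,w)=\langle W_w,v_\alpha\rangle+\frac z{\cos\beta_\alpha}\operatorname{Re}(we^{-3i\alpha}). \tag{17}$$

For $|w|\le1$,
$$|d_x\phi|+|d_x\chi^0|\le C,\qquad|\chi^0|\le C\cos\beta_\alpha,\qquad|\phi|\le Cz. \tag{18}$$
To see this, use polar coordinates $(\varrho,\theta)$ about $e_\alpha$. The distance in (16) is $\varrho$ times a smooth function of $(\varrho,\theta,\alpha,w)$. The point $-e_\alpha$ is handled by antipodal symmetry, and elsewhere everything is smooth. This gives the first two bounds. The third follows because $\phi$ vanishes on the equator.

We shall use the map into $C(\mathbb S^1)$ given by
$$U_\alpha(x,w)=\beta_\alpha(x)+\varepsilon\phi_\alpha(x,w)+\varepsilon^2\chi_\alpha(x,w),$$
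where $\chi$ is quadratic in $w$ and is chosen in §5.3.

**Vertical planes.** Fix $x$ and regard $\phi_\alpha(x,\cdot)$ as a loop of covectors on the $w$-plane. Let $k_\pm(x)$ be its defect, per unit Euclidean area, for the two orientations. We claim that, for an absolute constant $C_0$,
$$k_+\le-1\ \text{ where }z\ge\tfrac23,\qquad|k_\pm|\le C_0z^2\ \text{ everywhere}. \tag{19}$$
Where $z\ge\frac23$, we have $W_w=0$. Then (15) and (17) give $\operatorname{ar}\le1$ and
$$\operatorname{iv}=\frac3{2\pi}\int_0^{2\pi}\frac{z^2}{\cos^2\beta_\alpha}\,d\alpha=3z\ge2 .$$
In general, $\phi_\alpha(x,w)$ is a trigonometric polynomial in $\alpha$ of degree at most three, divided by the square root of one of degree at most two. So it has at most ten monotonicity intervals on the circle. By (18), its total variation in $\alpha$ is at most $Cz|w|$. This gives the second bound.

**Complex slopes.** Let $\sigma:T_x\mathbb S^2\to\mathbb C$ be complex-linear. On the graph of $\sigma$ at $(x,w)$, the differential of $U$ is
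$$\gamma=d_xU+d_wU\circ\sigma=v+\varepsilon\gamma^1+\varepsilon^2\gamma^2 .$$
The key point is that $\gamma^1_\alpha(v_\alpha)$ is a quadratic form in $v_\alpha$. Indeed, for $\sigma=s\,d\zeta$ with $s\in\mathbb C$, (15) and (17) give
$$\gamma^1(v)=\langle\nabla_vW_w,v\rangle+\langle W_{\sigma v},v\rangle+z^2\operatorname{Re}\big(s\,\overline{d\zeta(v)}^{\,2}\big)=:\langle Bv,v\rangle,$$
with $B$ symmetric and independent of $\alpha$. Therefore
$$|(1-\varepsilon B)\gamma|^2=1+\varepsilon^2Q+O(\varepsilon^3),$$
where
$$Q=Q^0(w,\sigma)+2\partial_v\chi+2\,d_w\chi(\sigma v),\qquad Q^0=|\gamma^1-Bv|^2-2\langle B\gamma^1,v\rangle .$$
The function $Q^0$ is quadratic in $(w,\sigma)$. By (18), $|Q^0|\le C(|w|+z|\sigma|)^2$.

Let $[Q]$ be the supremum-norm distance from the function $\alpha\mapsto Q$ to the space of quadratic forms in $v_\alpha$. A quadratic form can be absorbed by changing the inner product at order $\varepsilon^2$. So (14) gives, per unit round area and uniformly on compact sets,
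$$\operatorname{def}\gamma\le2\varepsilon^2[Q]+O(\varepsilon^3). \tag{20}$$

The left side of (16) has unit gradient for the pullback of the round metric by $\Theta_w$. Replace $w$ by $\varepsilon w$ and expand this identity. The first-order term of the dual metric must be $-2B$, and the second-order terms then give
$$[\,Q^0(w,0)+2\partial_v\chi^0\,]=0. \tag{21}$$

### 5.3. The amplitude and the second-order term

Fix $r_0\in(0,\frac12)$ with $C_0r_0^2\le\frac12$. Choose smooth, rotationally symmetric probability measures $\nu_+$ and $\nu_-$, compactly supported in $\{z>\frac23\}$ and $\{0<z<r_0\}$ respectively. There is a smooth radial function $\Gamma$, compactly supported in the $\zeta$-plane, with
$$d{*d\Gamma}=2\pi(\nu_+-\nu_-).$$
From now on, constants $C$ may depend on $\Gamma$. For a real function $f$, write $Df=df+i\,{*df}$. This is complex-linear.

Define
$$Q^1(w)=\frac d{d\kappa}\Big|_{\kappa=0}Q^0(w,\kappa w\,D\Gamma)+2\,d_w\chi^0\big(w\,D\Gamma(v)\big).$$
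This is quadratic in $w$. Its coefficients are smooth, compactly supported functions on the unit tangent bundle of the open hemisphere, and they are even under $v\mapsto-v$.

We use Funk's theorem: integration over great circles is a bijection of the space of smooth even functions on $\mathbb S^2$ onto itself (see [Gu]). Extend $Q^1$ antipodally and apply the theorem to its great-circle integrals, coefficient by coefficient. We obtain a smooth function $\rho(x,w)$, even in $x\in\mathbb S^2$, with the same integral as $Q^1$ over every half great circle crossing the open hemisphere.

Let $\chi^1_\alpha(x,w)$ be the integral of $\frac12(\rho-Q^1)$ along the geodesic from $-e_\alpha$ to $x$. It vanishes at both ends of each half circle. Hence
$$Q^1+2\partial_v\chi^1=\rho(x,w),\qquad|\chi^1|\le C|w|^2\cos\beta_\alpha,\qquad|\partial_v\chi^1|\le C|w|^2. \tag{22}$$

Fix a smooth $\eta:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Let $\kappa,\delta>0$ be small, with $\Gamma=0$ on $\{z\le2\delta\}$. Put
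$$\chi=\chi^0+\kappa\chi^1,\qquad\psi=\eta(z/\delta)\,e^{\kappa\Gamma}.$$
We estimate $[Q]$ at $(w,\sigma)=(\omega\psi,\omega D\psi)$, uniformly over unit complex numbers $\omega$.

- Where $z\ge2\delta$, we have $\sigma=\kappa w\,D\Gamma$. By (21) and (22), $[Q]\le C\kappa^2$.
- Where $\delta\le z\le2\delta$, we have $|\zeta|\asymp1/\delta$. The first and second $\zeta$-derivatives of $\psi$ are $O(\delta)$ and $O(\delta^2)$. By (15), $|\sigma v|\le C/\cos\beta_\alpha\le C/z$. So (18) and (22) give $|Q|\le C$.
- Where $z\le\delta$, we have $Q=0$.

Thus
$$\int_{\mathbb S^2_+}\max_\omega\,[Q]\le C(\kappa^2+\delta). \tag{23}$$

Define the signed measure
$$m=\frac1{2\pi}\big(\psi\,d{*d\psi}-d\psi\wedge{*d\psi}\big).$$
On $\{z\ge2\delta\}$ it equals $\kappa e^{2\kappa\Gamma}(\nu_+-\nu_-)$. On $\{z\le2\delta\}$ its total variation is at most $C$. By (19),
$$\int k_+\,dm^++\int k_-\,dm^-\le-\tfrac12\kappa+C(\kappa^2+\delta^2). \tag{24}$$

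### 5.4. The surface

Fix $\kappa,\delta,\varepsilon$. For $t>0$, put $A=*d\log(\psi+t)$ and $m_t=dA/2\pi$. The measure $m_t$ is smooth, is supported in $\{z\ge\delta\}$, and has total mass zero. As $t\to0$,
$$\psi A\to*d\psi,\qquad\psi^2m_t\to m, \tag{25}$$
pointwise and boundedly. Here we use that $d\psi=0$ wherever $\psi=0$.

Approximate $m_t$ by measures $\frac1N\sum_js_j\delta_{\zeta_j}$, with distinct points $\zeta_j$ in its support, signs $s_j=\pm1$, and $\sum s_j=0$. Do this so that the positive and negative parts converge weakly to $m_t^\pm$ as $N\to\infty$. Put
$$R_N=\prod_j(\zeta-\zeta_j)^{s_j},\qquad A_N=\tfrac1N\,d\arg R_N .$$
The forms $A_N$ and $A$ are the convolutions of these measures with the locally integrable kernel $*d\log|\zeta|$. Hence $A_N\to A$ in $L^1_{\rm loc}$.

Consider the $N$-sheeted surface
$$\{(x,\omega):\ \omega^N=R_N/|R_N|\}$$
over the hemisphere minus the points $\zeta_j$. Map it to $C(\mathbb S^1)$ by $U(x,\omega\psi(x))$. Its closure has one boundary circle $\{\zeta_j\}\times\{|\omega|=1\}$ over each $\zeta_j$. Near that circle, $(|\zeta-\zeta_j|,\omega)$ are smooth coordinates. Cap the circle with the disc
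$$w\mapsto U(\zeta_j,w),\qquad|w|\le\psi(\zeta_j).$$
The compatible orientation of this disc is $s_j$, because $N$ positive turns about $\zeta_j$ change $\arg\omega$ by $2\pi s_j$.

This gives a Lipschitz map of a compact oriented surface $M$. Let $T$ be $1/N$ times its current. Over $\{z\le\delta\}$ the map consists of $N$ copies of the hemisphere, and everywhere it is within $C\varepsilon$ of $(\beta_\alpha(x))_\alpha$. So for small $\varepsilon$ we have $\partial T=\partial S$ and $h(T)\le C\varepsilon$, and $T$ has collar $\delta/2$.

Stokes' theorem on the part over $\{z\ge\delta/2\}$ shows that $\int_M\operatorname{iv}=2\pi N$. Therefore
$$\mathbf M(T)\le2\pi+\frac1N\int_M\operatorname{def}. \tag{26}$$

**The sheets.** On the sheets, $dw=\omega(d\psi+i\psi A_N)$. For a real covector $a$, let $\mathcal D(x,a)$ be the maximum over $\omega$ of the defect at $w=\omega\psi$ with slope $\omega(d\psi+ia)$. This function is continuous.

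All products $\gamma_\alpha\wedge\gamma_{\alpha'}$ and $\gamma_\alpha\wedge\partial_\alpha\gamma_\alpha$ are affine in $a$, because $a\wedge a=0$. So $\mathcal D$ has at most linear growth in $a$. Consequently $a\mapsto\int_{\{z\ge\delta\}}\mathcal D(x,a(x))$ is continuous on $L^1$.

Let $N\to\infty$ and then $t\to0$. By (20), (23) and (25), the upper limit of the contribution of the sheets to (26) is at most
$$\int_{\{z\ge\delta\}}\mathcal D(x,*d\psi)\le C(\kappa^2+\delta)\varepsilon^2+O(\varepsilon^3).$$

**The discs.** A disc over $x$ with orientation $\pm$ has total defect $\psi(x)^2K_\pm(x)$. Here $K_\pm$ is continuous, and $K_\pm=\pi\varepsilon^2k_\pm+o(\varepsilon^2)$ uniformly on $\{z\ge\delta\}$. By (24) and (25), in the same limit the discs contribute
$$\int K_+\,dm^++\int K_-\,dm^-\le\pi\varepsilon^2\big(-\tfrac12\kappa+C\kappa^2+C\delta^2\big)+o(\varepsilon^2).$$

**Conclusion.** The two contributions sum to at most
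$$\varepsilon^2\big(-\tfrac\pi2\kappa+C\kappa^2+C\delta\big)+o(\varepsilon^2),$$
with $C$ independent of $\kappa$ and $\delta$. Fix $\kappa$, and then $\delta$, so that the bracket is less than $-\kappa$. For each small $\varepsilon$, choose $t$ small and then $N$ large. We obtain
$$\mathbf M(T)\le2\pi-\tfrac12\kappa\varepsilon^2,\qquad h(T)\le C\varepsilon .$$
Rescaling $\varepsilon$ proves Theorem 2(b). ∎
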